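\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\V}{\mathsf{V}}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\PR}{PR}
\DeclareMathOperator{\AR}{AR}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\poly}{poly}
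\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Low}{Low}

\begin{document}
\title{Bias vs structure of polynomials in every characteristic,\\ with nearly linear bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a polynomial of degree $d$ over $\F_q$ with bias at least $q^{-s}$. Bhowmick and Lovett showed, for prime fields and for fields of characteristic greater than $d$, that $f$ is a function of $c(d,s)$ polynomials of lower degree. In characteristic greater than $d$, a recent theorem of Chen and Ye gives $c=O_d(s)$. In smaller characteristic, including the field $\F_2$, the known bounds for general $d$ were of Ackermann type. We prove that $c=O_d(s\log^{O_d(1)}(2s))$ in every characteristic, which is optimal up to the logarithmic factor.

We also determine the fields over which bias implies low rank in degree $d$. Our bound holds whenever $\F_q$ is generated by its $d$-th powers, and over every other finite field there is no bound at all.
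\end{abstract}

\section{Introduction}

Let $\F=\F_q$ have characteristic $p$, and let $\chi$ be a nontrivial additive character of $\F$. Write $\mathcal P_d(\F^n)$ for the polynomials of total degree at most $d$, viewed as functions on $\F^n$. The \emph{bias} of $f\in\mathcal P_d(\F^n)$ is $|\E_x\chi(f(x))|$. Its \emph{rank}, $\rank_d(f)$, is the least $c$ such that $f$ is a function of $c$ members of $\mathcal P_{d-1}(\F^n)$.

Green and Tao~\cite{GT09} and Kaufman and Lovett~\cite{KL08} proved that a biased polynomial over a fixed prime field has bounded rank. Bhowmick and Lovett~\cite{BL15} made the bound uniform in the field: bias $q^{-s}$ gives rank at most $c(d,s)$, provided that $q$ is prime or $p>d$. All three proofs give Ackermann-type bounds. For $p>d$ the dependence on $s$ has since been made polynomial~\cite{Jan20,Mil19}, then nearly linear~\cite{MZ22}, and finally linear~\cite{CY26}. These improvements decompose the $d$-th derivative of $f$ and recover $f$ by dividing by $d!$, so they do not apply when $p\le d$. Our main theorem has no restriction on the characteristic.

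\begin{thm}\label{thm:main}
For every $d\ge2$ there is a constant $C=C(d)$ with the following property. Let $\F$ be a finite field whose $d$-th powers do not all lie in a proper subfield, and let $s\ge1$. If $f\in\mathcal P_d(\F^n)$ satisfies $|\E_x\chi(f(x))|\ge|\F|^{-s}$, then $f=\Gamma(g_1,\ldots,g_c)$ for some $g_1,\ldots,g_c\in\mathcal P_{d-1}(\F^n)$ and $\Gamma:\F^c\to\F$, where
\[
c\le C\,s\log^C(2s).
\]
\end{thm}

The polynomial $\sum_{i=1}^s x_{i,1}\cdots x_{i,d}$ has bias at least $q^{-s}$ and rank $\Omega_d(s)$ (see Section~\ref{sec:cons}). So only the logarithmic factor and the constant can be improved. One expects that the logarithmic factor can be removed for $p\le d$ as well. We do not prove this.

\subsection{Non-prime fields}

The hypothesis on $\F$ says that $(q-1)/(q'-1)$ does not divide $d$ for any proper subfield $\F_{q'}$. It holds if $q$ is prime, if $p>d$, or if $q>(d-1)^2$. Thus Theorem~\ref{thm:main} covers all fields treated in~\cite{BL15}, as well as large fields of small characteristic. The hypothesis is necessary.

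\begin{thm}\label{thm:converse}
Suppose that all $d$-th powers in $\F$ lie in a proper subfield. Then there are polynomials $f$ of degree $d$ over $\F$ with bias $1$ and with $\rank_d(f)$ arbitrarily large.
\end{thm}

The smallest example is $\sum_i x_i^3$ over $\F_4$, with the trace character.

\subsection{Symmetric forms and Gowers norms}

From now on all implicit constants depend only on $d$, and $\Ot(r)$ means $O(r\log^{O(1)}(2r))$. The following theorem replaces division by $d!$. The polarization $\pol$ and the divided power $\gamma_p$ are defined in Section~\ref{sec:prelim}.

\begin{thm}\label{thm:sym}
Let $u\in\F[x_1,\ldots,x_n]/(x_1^p,\ldots,x_n^p)$ be homogeneous of degree $d\ge2$, and suppose that $\pol(u)$ has partition rank at most $r$, where $r\ge1$. Then
\[
u=\sum_{i=1}^{\Ot(r)}g_ih_i+\gamma_p(u'),
\]
where $g_i,h_i$ are homogeneous of positive degree and $u'$ is homogeneous of degree $d/p$. The last term is absent unless $d/p$ is an integer greater than $1$.
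\end{thm}

Tao and Ziegler~\cite{TZ12} proved a qualitative theorem of this kind on the way to the inverse theorem for the Gowers norms. We obtain a quantitative form of that inverse theorem for polynomial phases.

\begin{cor}\label{cor:gowers}
Let $p$ be any prime, $d\ge2$ and $s\ge1$. If $f\in\mathcal P_d(\F_p^n)$ and $\|\chi(f)\|_{U^d}\ge p^{-s}$, then there is a non-classical polynomial $P:\F_p^n\to\mathbb R/\Z$ of degree less than $d$ with $|\E_x\chi(f(x))e^{-2\pi iP(x)}|\ge p^{-\Ot(s)}$.
\end{cor}

\subsection{Proof overview}

The top derivative of a biased polynomial has low partition rank by~\cite{CY26}. The difficulty is that the decomposition need not be symmetric.

The first step is a regularity lemma. Any $r$ multilinear forms lie in an ideal with $\Ot(r)$ generators that have only trivial relations in low degree. To prove it we study linear dependencies among the gradients of the generators at a generic common zero. Suppose that such a dependency moves in $\nu$ directions as the zero moves. We show that about $\nu$ generators can then be traded for $\Ot(\nu)$ generators of lower order. A lossy version of this statement can be iterated, halving the loss each time, and $O(\log r)$ iterations remove the loss entirely.

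The second step proves Theorem~\ref{thm:sym}. Expansions in a regular ideal have unique leading terms, so these terms inherit the symmetry of the form. Divided powers appear when a leading term contains the same generator $p$ times.

The third step uses the bias to remove the divided powers. Up to a function of lower degree polynomials, $\gamma_p(u')/p$ can be replaced by a lift of $u'$ divided by $p^2$. This is a non-classical polynomial that is killed by fewer derivatives, so we can iterate.

Logarithms are lost in two places: in the number of halving steps, and in passing to an extension field large enough to contain generic points.

\subsection{Related work}

For $p\le d$, better than Ackermann-type bounds were known in degrees three and four~\cite{HS10}. We know of none for general $d$. Fixed non-prime fields were studied in~\cite{BB15}, with degree measured by iterated derivatives. Mili\'cevi\'c~\cite{Mil23} showed that in characteristic two an approximately symmetric form can be far from every symmetric form. This is why we need exact regularity.

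Several ideas below come from earlier work. Taylor expansion at a smooth point is used to bound rank in~\cite{KLP,CM23,MZ22}. The passage to an extension of logarithmic degree is from~\cite{MZ22}. Regularizing relative to the lower layers of an ideal is due to Lampert and Ziegler~\cite{LZ21}, who obtain polynomial bounds for a stronger notion of regularity. The roles of divided powers, non-classical polynomials and multiplication by $p$ were found by Tao and Ziegler~\cite{TZ12}.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation and states the results we cite. The regularity lemma is proved in Section~\ref{sec:reg} and Theorem~\ref{thm:sym} in Section~\ref{sec:sym}. Section~\ref{sec:bias} proves Theorem~\ref{thm:main} and the remaining statements.

\section{Preliminaries}\label{sec:prelim}

Let $K$ be a field of characteristic $p$ and let $V=K^n$. For a set $S$ of \emph{slots}, $R_S$ is the space of multilinear forms in vectors $z_i\in V$, $i\in S$. We put $R_\emptyset=K$ and $R_e=R_{[e]}$. The \emph{order} of a form is its number of slots, and is always at most $d$.

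The partition rank $\PR(T)$ is the least number of terms in an expression of $T$ as a sum of products of two forms on complementary nonempty sets of slots. Over $\F_q$, the analytic rank is $\AR(T)=-\log_q\bias(T)$. Here $\bias(T)$ equals the probability that fixing all arguments but the last at random leaves the zero linear form. Analytic rank is subadditive and is at most the partition rank~\cite{Lov19}. It is additive on direct sums. It is $\Omega(1)$ for a nonzero form, whose bias is at most $1-(1-1/q)^{d-1}$.

\begin{thm}[Chen and Ye~\cite{CY26}]\label{thm:CY}
Over every finite field, a multilinear form $T$ of order between $2$ and $d$ satisfies $\PR(T)=O(\AR(T))$.
\end{thm}

We also use Warning's second theorem~\cite{LN}: if polynomials over $\F_p$ whose degrees sum to $D$ have a common zero, then their common zeros have density at least $p^{-D}$.

\paragraph{Divided powers.}
Let $A=K[x_1,\ldots,x_n]/(x_1^p,\ldots,x_n^p)$. For $u\in A_e$, the \emph{polarization} $\pol(u)\in R_e$ is the multilinear part of $u(z_1+\cdots+z_e)$. This map is well defined and injective, and we identify $u$ with $\pol(u)$. Multiplication in $A$ becomes the shuffle product $\sum_S u(z_S)u'(z_{S^c})$ of symmetric forms.

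For a symmetric form $u$ of order $e\ge1$, let $\gamma_k(u)$ be the sum of $u(z_{S_1})\cdots u(z_{S_k})$ over the unordered partitions of $[ke]$ into sets of size $e$. Counting partitions gives $\gamma_k(cu)=c^k\gamma_k(u)$ for scalars $c$, and
\begin{equation}\label{eq:PD}
\begin{aligned}
\gamma_k(u+u')&=\textstyle\sum_i\gamma_i(u)\gamma_{k-i}(u'),&\qquad \gamma_i(u)\gamma_j(u)&=\tbinom{i+j}{i}\gamma_{i+j}(u),\\
\gamma_k(uu')&=k!\,\gamma_k(u)\gamma_k(u'),&\gamma_k(\gamma_l(u))&=\tfrac{(kl)!}{k!\,(l!)^k}\gamma_{kl}(u).
\end{aligned}
\end{equation}
In particular $\gamma_k(u)=u^k/k!$ for $k<p$, and $\gamma_k(uu')=0$ for $k\ge p$. So if $u=\sum m_i$ is a sum of monomial terms of degree $e\ge2$, then $\gamma_k(u)$ lies in $A$:
\begin{equation}\label{eq:gamma}
\gamma_k(u)=\sum_{\sum k_i=k,\ k_i<p}\ \prod_i m_i^{k_i}/k_i!\,.
\end{equation}

\paragraph{Ideals.}
An \emph{ideal} $J$ consists of subspaces $J_S\subseteq R_S$, for $1\le|S|\le d$, which are preserved by relabelling slots and by multiplication with forms on disjoint slots. Put
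\[
J_S^-=\sum_{\emptyset\ne S'\subsetneq S}J_{S'}R_{S\setminus S'},\qquad Q_S=J_S/J_S^-,\qquad H_S=R_S/J_S,
\]
with $H_\emptyset=K$. The \emph{size} of $J$ is $|J|=\sum_e\dim Q_e$. Adjoining a form to $J$ increases the size by at most $d!$. We fix complements $G_e$ of $J_e^-$ in $J_e$, with bases, and complements $W_e$ of $J_e$ in $R_e$, with $W_0=K$.

A \emph{pattern} $\bS$ on a set of slots $\Omega$ is a collection of disjoint nonempty subsets, called \emph{blocks}. The set $S_0$ of remaining slots is its \emph{rest}. Write $\bS'\le\bS$ if every block of $\bS$ contains a block of $\bS'$. This is a partial order. Let $\Fil_\bS=\prod_{S\in\bS}J_S\cdot R_{S_0}$, and let $\Fil_\cF=\sum_{\bS\in\cF}\Fil_\bS$ for a family $\cF$. If $\bS'\le\bS$ then $\Fil_{\bS'}\subseteq\Fil_\bS$. By induction on the partial order, $\Fil_\bS$ is the sum of the images of the summands with $\bS'\le\bS$ under the multiplication map
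\begin{equation}\label{eq:mult}
\bigoplus_{\bS'}\Big(\bigotimes_{S\in\bS'}G_S\Big)\otimes W_{S'_0}\longrightarrow R_\Omega .
\end{equation}

\begin{define}[Regularity]
The ideal $J$ is \emph{regular} if \eqref{eq:mult} is injective whenever $|\Omega|\le d$.
\end{define}

Suppose that $J$ is regular, $\cF$ is closed downwards, and $\bS$ is maximal in $\cF$. Then multiplication induces an isomorphism
\[
\Big(\bigotimes_{S\in\bS}Q_S\Big)\otimes H_{S_0}\ \cong\ \Fil_\cF/\Fil_{\cF\setminus\{\bS\}} .
\]
We call the image of $T\in\Fil_\cF$ in this space its \emph{component} at $\bS$. Components commute with permutations of the slots that preserve $\cF$, and with passing to a larger regular ideal.

\section{A regularity lemma with nearly linear bounds}\label{sec:reg}

\begin{thm}\label{thm:reg}
Let $K$ be a finite field with $\log|K|\ge C\log^2(2r)$, where $C=C(d)$ is large enough. Every ideal over $K$ of size at most $r$ is contained in a regular ideal of size $\Ot(r)$.
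\end{thm}

We first state the two lemmas that drive the proof and deduce the theorem from them. They are proved in Sections~\ref{sec:vanish} and~\ref{sec:remove}.

\subsection{Basic definitions}

\paragraph{Chains.}
A \emph{chain} for $J$ is a sequence of vectors $v_1,\ldots,v_N$ built as follows. Start with a field $L_0$ of rational functions over $K$ in some parameters. Suppose that $v_1,\ldots,v_{j-1}$ are defined over $L_{j-1}$. Impose on $v_j$ the linear equations $g(v_A,\cdot)=0$ for all $A\subseteq[j-1]$ with $|A|<d$ and all $g\in G_{|A|+1}$, together with any set of \emph{extra} linear equations over $L_{j-1}$. Choose a maximal independent set of these equations, the \emph{pivot equations}, and solve them for as many coordinates. The other coordinates of $v_j$ are \emph{free}. They are new indeterminates, and generate $L_j$ over $L_{j-1}$.

The \emph{weight} of the chain is its total number of extra equations. We write $L=L_N$, and we may adjoin further parameters at any time. Every form in $J$ vanishes on distinct vectors of the chain.

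Regard each pivot equation as a rational function $\eta(x_1,\ldots,x_j)$ over $L_0$ that is linear in $x_j$. For an extra equation, we do this by writing its coefficients in the free coordinates. If it comes from a multilinear form over $L_0$, we may use that form instead.

\begin{lemma}\label{lem:taylor}
Let $\psi$ be a rational function on $V^N$ over $L_0$ which is defined and zero at $v$. Then $\psi(v+z)$ lies in the ideal of $L[[z]]$ generated by the series $\eta(v+z)$.
\end{lemma}
\begin{proof}
The Jacobian of the pivot equations in the non-free coordinates is block triangular and invertible. So the series $\eta(v+z)$ and the free coordinates of $z$ form a formal coordinate system. Setting the former to zero amounts to substituting the Taylor series of $v$ as a function of its free coordinates. This turns $\psi$ into the Taylor series of the zero function.
\end{proof}

For a power series $\psi(z)$, let $\psi_S$ be the part that is linear in each $z_i$ with $i\in S$ and does not involve the other $z_i$. We have $(\psi\psi')_S=\sum_{S'\subseteq S}\psi_{S'}\psi'_{S\setminus S'}$.

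\paragraph{Heights.}
A collection of rational functions has \emph{height} at most $\Delta$ if it can be written over a common denominator with all degrees at most $\Delta$. If $\Delta<|K|$, the indeterminates can be specialized in $K$ without making the denominator zero.

In this section chains have length $O(\log 2r)$, and ideals and weights have size $\Ot(r)$. Our constructions use polynomial operations of bounded degree, partial derivatives, and Cramer's rule for systems of rank $(2r)^{O(1)}$. Taylor expansions and formal changes of coordinates are needed only up to order $d$, and reduce to these operations. One round of such operations, even applied to $(2r)^{O(1)}$ systems at once, multiplies the height by $(2r)^{O(1)}$. Each lemma below uses $O(1)$ rounds, including those spent on auxiliary chains. We put $\Delta_N=(2r)^{C_1(N+1)}$, with $C_1$ large enough to absorb these factors when $N$ is increased by one.

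\paragraph{Relations.}
A \emph{relation of order $e$} on a chain is an identity of linear forms
\[
\sum_{A\subseteq[N],\ |A|\le e-1}\lambda_A(v_A,\cdot)=0,\qquad\lambda_A\in J_{|A|+1}\otimes L .
\]
The $\lambda_A$ with $|A|=e-1$ are its \emph{top coefficients}. The \emph{variation} of a top coefficient is the dimension of the $L$-span, in $Q_e\otimes L$, of its partial derivatives with respect to all the indeterminates.

\begin{define}
Property $\V(N,c)$ says that for every chain of length at most $N$, and every relation on it, with height at most $\Delta_N$, each top coefficient has variation at most $c+a$, where $a$ is the weight of the chain.
\end{define}

This property also bounds the number of dependencies. For each $A$, fix an ordering of the arguments, and consider the linear forms $g(v_A,\cdot)$ for basis elements $g\in G_{|A|+1}$. Apply $\V(N,c)$ to a generic dependency of order $e$, with new parameters as coefficients. It shows that the coefficients at any one top set $A$ span a space of dimension at most $c+a$. Summing over $A$ gives:
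\begin{equation}\label{eq:dep}
\text{the forms $g(v_A,\cdot)$ become independent after deleting $(N+1)^d(c+a)$ of them.}
\end{equation}

\paragraph{Generators.}
Fix $e\le d$ and a chain. A \emph{generator} is a form $y=g(v_A,z_S)$, where $S$ is a nonempty proper subset of $[e]$ and $g$ is a basis element of $G_{|A|+|S|}$. Its \emph{shape} is $(A,S)$, its \emph{level} is $|A|+|S|$, and it is \emph{marked} if $A\neq\emptyset$. The unmarked generators generate $J_e^-$. Let $\ft^k\subseteq R_e\otimes L$ be spanned by the multiples of products of $k$ marked generators on disjoint slots, so that $\ft^{e+1}=0$. Let $\Low(\rho)$ be the set of forms of partition rank at most $\rho$ over $L$. We omit $\otimes L$ when no confusion can arise.

Substitute distinct chain vectors into some slots of a form in $J$, in any order, leaving a nonempty proper subset of $[e]$ free. The result is a sum of multiples of generators. Hence a multiple of a product of $k$ such forms lies in $J_e^-+\ft^k$.

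Below, $\poly(N)$ denotes a polynomial depending only on $d$.

\begin{lemma}[Vanishing of cofactors]\label{lem:vanish}
Assume $\V(N+e,c)$, and take a chain of length $N$ and weight $a$. Suppose that we have at most $N$ identities $\sum_y y\,C_y=E$ in $R_e\otimes L$. In each of them $y$ runs over generators, with one fixed ordering of the arguments for each shape, and $E$ is given as a sum of at most $\rho$ products. Then the chain extends by $w_1,\ldots,w_e$, with total weight $\poly(N)(c+a+\rho)$, so that all the $C_y$, and both factors of every product in every $E$, vanish at $w=(w_1,\ldots,w_e)$.
\end{lemma}

\begin{lemma}[Removing the chain]\label{lem:remove}
Assume $\V(N+d(d+1),c)$, and take a chain of length $N$ and weight $a$. Let $\lambda\in J_e^-+\ft^1+\Low(2^da)$, with a decomposition of height $(2r)^{O(1)}\Delta_N$. Suppose that the partial derivatives of $\lambda$ span a space of dimension $\nu$. Then over the field of an extended chain,
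\[
\lambda\in J_e^-+\Low\big(\poly(N)(c+a+\nu)\big).
\]
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:reg}}

Let $N_*=C_2\log(2r)$. Let $B=7\,d!\poly(N_*)$, with the polynomial of Lemma~\ref{lem:remove}, which we take to be increasing and at least $1$. Among the ideals containing the given one, choose $J$ to minimize
\[
\Phi(J)=\sum_eB^e\dim Q_e .
\]
Then $|J|\le B^dr=\Ot(r)$. We show that $J$ is regular.

\paragraph{Derivatives are few.}
Let $\lambda$ be as in Lemma~\ref{lem:remove}, with $N+d(d+1)\le N_*$, and suppose that its partial derivatives lie in $G_e\otimes L$. We claim that
\begin{equation}\label{eq:few}
\nu\le c/2+a .
\end{equation}
Suppose not. Then $c+a+\nu\le3\nu$, so $\lambda=\Lambda+\sum_{l\le\rho}a_lb_l$ with $\Lambda\in J_e^-$ and $\rho\le3\poly(N_*)\nu$. By the product rule, each derivative of $\lambda$ lies in $J_e^-$ plus the ideal generated by the $a_l$ and $b_l$.

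All these objects have height $(2r)^{O(N_*)}<|K|$. So we can specialize them to $K$ and keep $\nu$ of the derivatives independent. Adjoin the specialized $a_l,b_l$ to $J$. Then $\dim Q_e$ drops by at least $\nu$, no $\dim Q_m$ with $m>e$ grows, and the lower orders gain at most $2\,d!\,\rho<B\nu$ dimensions in total. This lowers $\Phi$, a contradiction.

\paragraph{Halving.}
We show that $\V(N+d(d+1),c)$ implies $\V(N,c/2)$. We may assume $a<|J|$, since no variation exceeds $|J|$.

Take a relation of order $e$ with top coefficient $\lambda_{A_0}$, and regard the $\lambda_A$ as functions of the free coordinates. Apply Lemma~\ref{lem:taylor} to $\sum_A\lambda_A(x_A,\cdot)$, and take the part that is multilinear in $z_{A_0}$. We obtain an identity of forms on $e$ slots, the last being the slot marked by the dot. On the left is $\lambda_{A_0}$ plus multiples of partial evaluations of forms in $J$, each on a proper subset of the slots. On the right are multiples of the $\eta(v+z)_S$ with $\emptyset\ne S\subseteq A_0$. At most $2^da$ of the latter come from extra equations. Hence
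\[
\lambda_{A_0}\in J_e^-+\ft^1+\Low(2^da).
\]
The same holds for its projection $\lambda$ to $G_e\otimes L$, and \eqref{eq:few} bounds the variation by $c/2+a$.

Property $\V(N_*,|J|)$ is trivial. If $C_2$ is large enough, we can halve until $c<1$ and still have $N\ge d+d(d+1)$. Variations are integers, so $\V(d+d(d+1),0)$ holds.

\paragraph{Regularity.}
Suppose that $\sum_\mu y^\mu C_\mu=0$ in $R_\Omega$. Here $y^\mu$ runs over the products of basis elements $y=g(z_S)$ on disjoint sets $S\subseteq\Omega$, and each $C_\mu$ lies in the complement $W$ on the remaining slots. Among the nonzero $C_\mu$ choose one, $C$, for which $y^\mu$ has the fewest factors. Order $\Omega$ so that the $e$ slots of $C$ come first, and let $w$ be a chain of weight zero indexed by $\Omega$.

The series $y(w+z)$ vanish at $z=0$. Their linear parts are independent: the derivatives in the last slot of $S$ are independent by \eqref{eq:dep}, and the system is triangular. Looking at the terms of lowest degree in $z$ gives $C(w)=0$. In particular $e\ge1$.

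Apply Lemma~\ref{lem:taylor} to $C$ and the chain $w_1,\ldots,w_e$, and take multilinear parts. This gives $C=g+\lambda$ with $g\in G_e\otimes L$ and $\lambda\in J_e^-+\ft^1$. Since $C$ is defined over $K$, the derivatives of $\lambda$ lie in $G_e\otimes L$. Now \eqref{eq:few} with $c=a=0$ gives $\nu=0$, and Lemma~\ref{lem:remove} gives $\lambda\in J_e^-$. So $C\in J_e\cap W_e=0$, a contradiction. \qed

\subsection{Proof of Lemma~\ref{lem:vanish}}\label{sec:vanish}

A multilinear form is made to vanish at $w$ by one extra equation at its last slot. We treat the factors of the $E$ in this way. The $C_y$ may be too numerous for this, so we must bound the rank of the equations that they impose.

Call a form \emph{$m$-required} if it is a factor of some $E$, or is a $C_y$ with $y$ of level greater than $m$. We prove the following statement by descending induction on $m$.
\begin{quote}
Let $w_1,\ldots,w_{l-1}$ be a partial extension, of total weight $a'$, at which all $m$-required forms with last slot less than $l$ vanish. Then it can be completed, with total weight $\poly(N)(c+a'+\rho)$, so that all $m$-required forms vanish.
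\end{quote}
The case $m=d$ is clear, and the case $m=0$, $l=1$ is the lemma.

Assume the statement for $m$. To prove it for $m-1$, it suffices to choose the next vector $w_l$, since there are at most $d$ vectors to choose. Use the statement for $m$ to complete the partial extension to an auxiliary chain $w'$, of weight $a''=\poly(N)(c+a'+\rho)$. Let $U$ be the subspace in which $w'_l$ is generic.

Fix an identity, and a shape $(A,S)$ of level $m$ such that $l$ is the last slot of $[e]\setminus S$. Pick $j\in S$ and differentiate the identity in $z_j$ at $w'$. All generators and all factors of $E$ vanish at $w'$, so we get
\[
\sum_{y\text{ involving slot }j}C_y(w')\,y(w'_1,\ldots,w'_{j-1},\ \cdot\ ,w'_{j+1},\ldots,w'_e)=0 .
\]
Generators of level greater than $m$ do not contribute, so this is a relation of order $m$. One of its top coefficients has the coordinates $C_y(w')$, for $y$ of shape $(A,S)$. Its variation is at most $c+a''$. Differentiating in the free coordinates of $w'_l$ shows that the linear map
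\[
u\mapsto\big(C_y(w_1,\ldots,w_{l-1},u)\big)_{y\text{ of shape }(A,S)}
\]
has rank at most $c+a''$ on $U$. There are $\poly(N)$ identities and shapes. We take $w_l$ generic in the common kernel of these maps in $U$. \qed

\subsection{Proof of Lemma~\ref{lem:remove}}\label{sec:remove}

Suppose that, on a chain $v_1,\ldots,v_N$ of weight $a$,
\[
\lambda=\Lambda_0+\Lambda_k+E,\qquad\Lambda_0\in J_e^-,\quad\Lambda_k\in\ft^k,\quad\PR(E)\le\rho .
\]
We extend the chain by $e+1$ vectors and obtain such a decomposition with $k+1$ in place of $k$. The new weight and the new $\rho$ will be $\poly(N)(c+a+\rho+\nu)$. Doing this for $k=1,\ldots,e$ proves the lemma, because $\ft^{e+1}=0$.

\paragraph{Step 1: derivations that fix $\lambda$.}
Let $i\le N$, and let $u$ satisfy all the equations $g(v_A,u)=0$. Consider the tangent vector with $u$ in position $i$ and zero elsewhere. It satisfies the linearization of every pivot equation coming from $J$, and the extra equations impose at most $a$ further conditions on $u$. If these hold, there is a derivation of $L$ over $L_0$ that sends $v_i$ to $u$ and the other $v_j$ to zero. It depends linearly on $u$, and it kills $\lambda$ after at most $\nu$ more conditions.

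Extend the chain by a vector $x$, with these $N(a+\nu)$ conditions as extra equations. We get derivations $D_i:L\to L(x)$ with
\[
D_iv_i=x,\qquad D_iv_j=0\quad(j\ne i),\qquad D_i\lambda=0 .
\]
If $y$ has shape $(A,S)$ with $i\in A$, then $D_iy$ is obtained from $y$ by replacing $v_i$ with $x$. Otherwise $D_iy=0$. Let $\cY_i$ be the list of all generators $y$ of the original chain, together with the $D_iy$ for which $i\in A$.

\paragraph{Step 2: a base point.}
Write $\Lambda_0$ as a sum of multiples of unmarked generators, and $\Lambda_k$ as a sum of multiples of products of $k$ marked generators. Then $D_i\Lambda_0+D_i\Lambda_k=-D_iE$ is an identity of the form $\sum_{y\in\cY_i}y\,C_y=-D_iE$, where we group each term of $D_i\Lambda_k$ under a factor that is marked or differentiated. The right side has at most $2\rho$ products. Apply Lemma~\ref{lem:vanish} to these $N$ identities to obtain $w=(w_1,\ldots,w_e)$.

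The series $y(w+z)$, for $y\in\cY_i$, have no constant term. Apply \eqref{eq:dep} to their derivatives in the last slot. For each $i$, their linear parts become independent after a few are deleted. Call a generator $y$ \emph{bad} if $y$ or $D_iy$ is deleted for some $i$, and \emph{good} otherwise. The number of bad generators is $\rho':=\poly(N)(c+a+\rho+\nu)$.

Let $\Lambda_0'$ and $\Lambda_k'$ be the sums of the terms with only good generators. The remaining terms can be grouped as $\sum_{y\text{ bad}}y\,B_y$, which has partition rank at most $\rho'$. In $D_i(yB_y)=(D_iy)B_y+y\,D_iB_y$, each nonzero product has both factors vanishing at $w$. If $y$ is unmarked or $k=1$, this is what Lemma~\ref{lem:vanish} gave. If $y$ is marked and $k\ge2$, it holds because every term of $B_y$ contains another generator. Therefore
\begin{equation}\label{eq:syz}
D_i\Lambda_0'+D_i\Lambda_k'\ \text{ is a sum of $O(\rho+\rho')$ products of two forms vanishing at $w$.}
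\end{equation}

\paragraph{Step 3: undoing the derivative.}
Split $\Lambda'_k$ into $\poly(N)$ parts according to the set of shapes of the $k$ generators. Fix one part $\Lambda=\sum_\mu y^\mu C_\mu$, with shapes $\tau_1,\ldots,\tau_k$. Choose an index $i$ in the set $A$ of the shape $\tau_1$.

Expand all forms at $w+z$. The good generators $y$, and their derivatives $D_iy$ in $\cY_i$, extend to a formal coordinate system. Define a ring homomorphism $\theta$ into power series with polynomial coefficients in $s_1,\ldots,s_k$ by
\[
D_iy\mapsto s_1y\quad(y\text{ good of shape }\tau_1),\qquad y\mapsto s_ly\quad(y\text{ good of shape }\tau_l,\ l\ge2).
\]
It sends the other coordinates from $\cY_i$ to zero and fixes the remaining coordinates.

Apply $\theta$ to \eqref{eq:syz} and take the coefficient of $s_1\cdots s_k$. On the left, a term survives only if it comes from $\Lambda$ and its factor of shape $\tau_1$ was differentiated. The result is $\sum_\mu y^\mu C_\mu^0$, where $C_\mu^0$ is obtained from $C_\mu(w+z)$ by setting the coordinates from $\cY_i$ to zero. On the right we get $O(\rho+\rho')$ products of two series without constant term. So the multilinear part of $\sum_\mu y^\mu C^0_\mu$ has partition rank $O(\rho+\rho')$.

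The difference $\Lambda(w+z)-\sum_\mu y^\mu C^0_\mu$ lies in the $(k+1)$-st power of the ideal generated by the series $y(w+z)$, $y\in\cY_i$. Its multilinear part therefore lies in $J_e^-+\ft^{k+1}$, for the extended chain. The multilinear part of $\Lambda(w+z)$ is $\Lambda$ itself. Summing over the parts of $\Lambda'_k$, and adding back the bad terms, gives the required decomposition. \qed

\section{Low partition rank implies low rank}\label{sec:sym}

We prove Theorem~\ref{thm:sym} by symmetrizing one more slot at a time. Until Section~\ref{sec:symproof}, $K$ is a finite field with $\log|K|\ge C\log^2(2r)$ for a large enough $C=C(d)$.

Let $\Omega=X\sqcup Y$. A form on $S\subseteq\Omega$ is \emph{$X$-classical} if it lies in $A_{|S\cap X|}\otimes R_{S\setminus X}$. The \emph{type} of $S$ is $(|S\cap X|,S\setminus X)$. We multiply $X$-classical forms by the shuffle product in the $X$-slots and the ordinary product in the $Y$-slots. We write $\gamma_k(a)$ only when $k=1$, or when $a$ has type $(i,\emptyset)$ with $i\ge2$. Let $Q^X_S$ and $H^X_S$ be the images of the $X$-classical members of $J_S$ and $R_S$.

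\begin{prop}\label{prop:sym}
Let $|J|\le r$, and let $\cM\subseteq J_\Omega^-$ be a set of $X$-classical forms. There is a set of $\Ot(r)$ $X$-classical forms $a$, on nonempty proper subsets of $\Omega$, such that every $T\in\cM$ is a sum of terms $\gamma_k(a)\,b$ with $k\ge1$ and $b$ $X$-classical.
\end{prop}

The proof is an induction on $(|\Omega|,|X|)$ in lexicographic order. It uses two lemmas. The first deals with factors that contain all of $X$, and the second with the others.

\begin{lemma}\label{lem:bertini}
Let $X\ne\emptyset$. Call a form on a nonempty proper subset $S\subset\Omega$ \emph{acceptable} if $X\not\subseteq S$ or the form is $X$-classical. Suppose that each member of a set $\cM$ of $X$-classical forms on $\Omega$ is a sum of multiples of the same $r$ forms on nonempty proper subsets. Then the same is true with $O(r)$ acceptable forms.
\end{lemma}

\begin{lemma}\label{lem:graded}
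Assume Proposition~\ref{prop:sym} for $(\Omega,X)$ and for all smaller sets of slots. Let $\cF$ be a family of patterns that is closed downwards and invariant under permutations of $X$, and that contains neither $\emptyset$ nor $\{\Omega\}$. Let $\cM\subseteq\Fil_\cF$ be a set of $X$-classical forms, where $|J|\le r$. Then $J$ can be enlarged to a regular ideal of size $\Ot(r)$ so that, for every maximal $\bS\in\cF$, the component of every $T\in\cM$ lies in $\bigotimes_{S\in\bS}Q_S^X\otimes H^X_{S_0}$.
\end{lemma}

For a regular $J$, choose $X$-classical $g_\alpha\in J$ whose classes form a basis of $Q^X$ in each type. A \emph{standard monomial} is a product $\prod_\alpha\gamma_{k_\alpha}(g_\alpha)$. When $g_\alpha$ is a linear form in an $X$-slot, we allow $k_\alpha<p$ and use $g_\alpha^{k_\alpha}/k_\alpha!$.

An orbit $o$ of patterns under permutations of $X$ is determined by the multiset of the types of its blocks. For $\bS\in o$, the standard monomials with these types give the orbit sums of distinct basis tensors in $\bigotimes_{S\in\bS}Q^X_S$. So their images are linearly independent. If no block is a singleton, they span all the tensors that are invariant under exchanging blocks of equal type.

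\subsection{Proof of Lemma~\ref{lem:bertini}}

We induct on $|Y|$, allowing the ground field to be a field of rational functions. The construction takes $O(1)$ rounds in the sense of Section~\ref{sec:reg}, so the final identities can be specialized to $K$.

Let $T_\alpha$ be a basis of the span of $\cM$, and let $T=\sum_\alpha t_\alpha T_\alpha$ with new parameters $t_\alpha$. Then $T=\sum_{i\le r}a_ib_i$. For $\omega\in\Omega$ and $u\in V$, let $T_{\omega,u}$ be the result of putting $u$ in slot $\omega$. It is a sum of multiples of the factors $a_i$, $b_i$ that do not involve $\omega$. If $\omega\in X$, these factors are acceptable.

Suppose that $\omega\in Y$. At most $r$ factors are linear forms in the slot $\omega$ alone. For $u$ in their common kernel, $T_{\omega,u}$ is a sum of multiples of factors on proper subsets of $\Omega\setminus\{\omega\}$. By induction these may be replaced by $O(r)$ acceptable forms. For $u$ in a basis of a complement of the kernel, we use the acceptable form $T_{\omega,u}$ itself.

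We now have $O(r)$ acceptable forms on whose common zeros all the $T_{\omega,u}$ vanish. Let $v$ be the chain for the zero ideal in which each of these forms is imposed, as an extra equation, at its last slot. Then $T$ and its gradient vanish at $v$. Differentiating $T(v)=0$ in $t_\alpha$ gives $T_\alpha(v)=0$. By Lemma~\ref{lem:taylor}, each $T_\alpha$ is a sum of multiples of partial evaluations at $v$ of our forms. There are $O(r)$ of these evaluations, and they are acceptable. \qed

\subsection{Proof of Lemma~\ref{lem:graded}}

For an orbit $o$, let $\Fil^X_o\subseteq\Fil_o$ be spanned by the products $\prod_l\gamma_{k_l}(a_l)\cdot b$. Here $a_l\in J$ and $b$ are $X$-classical, and $o$ has $k_l$ blocks of the type of $a_l$ for each $l$. Let $\Fil^X_\cG$ be the sum of these spaces over the orbits in an invariant family $\cG$. Members of $\Fil^X_\cF$ have components of the required kind, so it suffices to enlarge $J$ until $\cM\subseteq\Fil_\cF^X$.

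Adjoin the forms given by Proposition~\ref{prop:sym}. Then $\cM\subseteq\Fil^X_\cG$, where $\cG$ consists of all patterns except $\emptyset$ and $\{\Omega\}$. We shrink $\cG$ to $\cF$ one orbit at a time. Make $J$ regular by Theorem~\ref{thm:reg}, and let $o$ be an orbit of maximal patterns of $\cG$ that is not in $\cF$.

Consider a product $\prod_l\gamma_{k_l}(a_l)\cdot b$ in $\Fil^X_o$. Write each $a_l$ as a combination of the $g_\alpha$ plus an $X$-classical form $a_l^-\in J^-$, and expand by \eqref{eq:PD}. We get multiples of standard monomials, and terms with a factor $\gamma_i(a_l^-)$, $i\ge1$. The latter terms lie in $\Fil_{\cG\setminus o}$.

Apply Proposition~\ref{prop:sym} to all the $X$-classical forms in $J_S^-$, for each $S\subsetneq\Omega$. Let $J'$ be obtained by adjoining the resulting forms $a'$ to $J$. Then $a_l^-$ is a sum of terms $\gamma_k(a')b'$ with $a'$ on fewer slots. By \eqref{eq:PD}, $\gamma_i(a_l^-)$ is a sum of multiples of products of divided powers of the $a'$, with at least one $a'$ inside each of the $i$ original blocks. So the terms with a factor $\gamma_i(a_l^-)$ also lie in $\Fil^X_{\cG\setminus o}(J')$.

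Thus every $T\in\cM$ can be written as
\[
T=\sum_\mu \mu\,b_\mu+T',\qquad T'\in\Fil_{\cG\setminus o}(J)\cap\Fil^X_{\cG\setminus o}(J'),
\]
where $\mu$ runs over standard monomials and each $b_\mu$ is $X$-classical. Since $T\in\Fil_\cF$, its components on $o$ are zero. By the independence of the standard monomials, each $b_\mu$ is zero or lies in $J$. Treating $b_\mu$ as one more block shows that $\mu b_\mu\in\Fil^X_{\cG\setminus o}$. Hence $\cM\subseteq\Fil^X_{\cG\setminus o}(J')$. There are $O(1)$ orbits, so the final size is $\Ot(r)$. \qed

\subsection{Proof of Proposition~\ref{prop:sym}}

The case $X=\emptyset$ is trivial. Otherwise apply Lemma~\ref{lem:bertini}. A multiple of an $X$-classical form containing all of $X$ is already a term of the required kind, and we subtract all such terms. After changing $J$, we may assume that $\cM\subseteq\Fil_\cF$, where $\cF$ consists of the patterns that have a block not containing $X$. Let $\cF_0\subseteq\cF$ consist of those that have a block which is a singleton or is contained in $Y$. Both families are closed downwards. We shrink $\cF$ to $\cF_0$ one orbit at a time.

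Let $\bS$ be maximal in $\cF$ and not in $\cF_0$. Some block of $\bS$ meets $X$ and does not contain it. So if $S$ is any block of $\bS$, or its rest, then $X'=X\cap S$ is a proper subset of $X$. The forms in $\cM$ are $X'$-classical, and Lemma~\ref{lem:graded} applies to $X'$ by induction. After an enlargement of $J$, it shows that the tensor factor at $S$ of each component lies in $Q^X_S$, or in $H^X_S$ if $S$ is the rest. Doing this for each $S$ in turn puts the component of every $T\in\cM$ in $\bigotimes_{S\in\bS}Q^X_S\otimes H^X_{S_0}$.

The component is also invariant under exchanging blocks of equal type, because $T$ is symmetric in $X$. No block is a singleton. So it is the component of a sum $\sum_\mu\mu\,b_\mu$ of $X$-classical multiples of standard monomials. This sum is of the required kind, and uses only the $\Ot(r)$ forms $g_\alpha$. Subtracting it removes the component at $\bS$ and, by symmetry, on the whole orbit of $\bS$.

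After $O(1)$ steps we have $\cM\subseteq\Fil_{\cF_0}$. Let $\pi$ be a projection of $V$ onto the common kernel of $J_1$. For $T\in\cM$, let $T^\pi$ be the result of applying $\pi$ in each $X$-slot. Then $T-T^\pi$ is a sum of $X$-classical multiples of a basis of $J_1$. Also $T^\pi=\sum h\,C_h$, where $h$ runs over bases of the spaces $G_S$ with $S\subseteq Y$. Apply a linear projection $R_X\to A_{|X|}$ to this identity. It fixes $T^\pi$ and each $h$, and makes each $C_h$ $X$-classical. \qed

\subsection{Proof of Theorem~\ref{thm:sym}}\label{sec:symproof}

Let $K$ be an extension of $\F$ of degree $\Theta(\log^2(2r))$. Apply Proposition~\ref{prop:sym} over $K$, with $Y=\emptyset$, to the ideal generated by the factors in a decomposition of $\pol(u)$. Expand each of the resulting forms $a$ in a basis of $K$ over $\F$. By \eqref{eq:PD}, $u$ is a sum of terms $\gamma_k(a)b$, with $\Ot(r)$ forms $a$ that are now defined over $\F$. Applying an $\F$-linear projection $K\to\F$ to coefficients, we may take the $b$ over $\F$ too. Collecting terms leaves $\Ot(r)$ of them.

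It remains to treat the terms in which $b$ is a scalar. For these $k\ge2$ and $\deg a\ge2$. If $k$ is not a power of $p$, some $\binom ki$ with $0<i<k$ is nonzero modulo $p$, so $\gamma_k(a)$ is a product. If $k$ is a power of $p$, then $\gamma_k(a)$ is a nonzero multiple of $\gamma_p(\gamma_{k/p}(a))$, by \eqref{eq:PD}. Every scalar is a $p$-th power, so these terms have the form $\gamma_p(u_l)$. Finally, $\sum_l\gamma_p(u_l)$ differs from $\gamma_p(\sum_lu_l)$ by a sum of multiples of the $u_l$. \qed

\section{Bias implies low rank}\label{sec:bias}

\subsection{Notation and preliminaries}

Let $q=p^m$. Let $\cO$ be the ring of Witt vectors of $\F$, with Frobenius automorphism $\varphi$, Teichm\"uller lift $[\cdot]$ and trace $\Tr$ to $\Z_p$; see~\cite{Ser}. Put $e(t)=e^{2\pi it}$ for $t\in\mathbb Q_p/\Z_p$. After multiplying $f$ by a constant, we may assume that $\chi(x)=e(\Tr[x]/p)$. The bias of a function $P:\F^n\to\cO[1/p]/\cO$ is $|\E_xe(\Tr P(x))|$.

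Polynomials over $\cO$ are functions built from the monomials $[x]^\alpha$ with $0\le\alpha_i<q$. Expand the $\alpha_i$ in base $p$, and regard $[x]^\alpha$ as a monomial in the variables $x_{i,a}=[x_i]^{p^a}$, $a\in\Z/m$, with all exponents below $p$. Its \emph{digit type} $\tau=(\tau_a)$ records its degree in each group of variables. Its \emph{digit sum} is $\sum_a\tau_a$, and its degree is $\deg\tau=\sum_{a=0}^{m-1}\tau_ap^a$.

There are $O(1)$ digit types of degree at most $d$. When monomials are multiplied, either their digit types add or a carry lowers the digit sum. The map $\varphi$ shifts digit types cyclically. It multiplies the degree by $p$ modulo $q-1$, and increases it by a factor of at most $p$.

\begin{define}[Expansions]
A \emph{term of depth $j\ge0$} is an expression $p^{-j-1}\varphi^j(c[x]^\alpha)$ with $c\in\cO$ and $\alpha\ne0$. If $\alpha$ has digit sum $w$, the term has \emph{additive degree} $w+j(p-1)$ and \emph{cost} $p^j|\alpha|$. An \emph{expansion} is a sum $P$ of terms of cost at most $d$. Its \emph{leading pair} $(D,j)$ is the lexicographically largest value of (additive degree, depth), and the terms attaining it are its \emph{leading terms}.
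\end{define}

Note that $D\le d$. A term with $c\in p\cO$ is zero if $j=0$, and otherwise can be rewritten at depth $j-1$ with no greater cost.

\begin{lemma}\label{lem:terms}
\emph{(a)} If $U$ is a polynomial over $\cO$ with $p^j\deg U<d$, then $U\bmod p^{j+1}$ is a function of $O(1)$ members of $\mathcal P_{d-1}(\F^n)$.

\emph{(b)} A term of additive degree $D$ is killed by any $D+1$ derivatives.
\end{lemma}
\begin{proof}
(a) We may assume that $U$ is nonconstant, so that $j=O(1)$. Modulo $p^{j+1}$, write $U=\sum_{l\le j}p^lU_l$, where $U_l$ is a sum of Teichm\"uller lifts of monomial terms over $\F$. The $i$-th Witt coordinate of a sum of Teichm\"uller lifts is a polynomial of degree $p^i$ in the summands. So the first $j+1$ Witt coordinates of $U_l$ are polynomials of degree less than $d$.

(b) Let $\zeta$ be a primitive $p$-th root of unity and $\varpi=\zeta-1$, so that $p$ is a unit times $\varpi^{p-1}$. By Stickelberger's theorem~\cite[Proposition~6.13]{Was}, $\sum_{x\in\F}[x]\psi(x)$ is divisible by $\varpi^{m(p-1)-1}$ for every additive character $\psi$ with values in $\cO[\zeta]$. By Fourier inversion, each $\varpi x_{i,a}$ is an $\cO[\zeta]$-combination of characters. So is $\varpi^w[x]^\alpha$, where $w$ is the digit sum. A derivative multiplies each character by a multiple of $\varpi$. After $w+j(p-1)+1$ derivatives, $[x]^\alpha$ is therefore divisible by $\varpi^{j(p-1)+1}$. Its values lie in $\cO$, so they are divisible by $p^{j+1}$.
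\end{proof}

Write the sum of the leading terms as $p^{-j-1}\varphi^j(U)$. The monomials of $U$ have digit sum $w=D-j(p-1)$. Let $\widetilde U=\sum_{k\in\Z/m}\varphi^kU$. Let $\widetilde U_\tau$ be its part of digit type $\tau$, and let $\widetilde u_\tau$ be the reduction of that part modulo $p$, viewed in $\F[x_{i,a}]/(x_{i,a}^p)$.

\begin{lemma}\label{lem:top}
If an expansion $P$ has bias at least $q^{-s}$, where $s\ge1$, and $w\ge2$, then $\PR(\pol\widetilde u_\tau)=O(s)$ for every $\tau$.
\end{lemma}

\begin{lemma}\label{lem:step}
Let $P$ be an expansion with $D\ge2$ and bias at least $q^{-s}$, where $s\ge1$. Assume either that $\F$ satisfies the hypothesis of Theorem~\ref{thm:main}, or that all leading terms have cost less than $d$. Then there is an expansion $P'$, with a smaller leading pair and bias at least $q^{-\Ot(s)}$, such that $P-P'$ is a function of $\Ot(s)$ members of $\mathcal P_{d-1}(\F^n)$. It is obtained by removing the leading terms and adding new terms. Under the second assumption, all the new terms have cost less than $d$.
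\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Remove the constant term of $f$. Lifting its coefficients gives an expansion $P=f/p$ of depth zero, whose value determines the value of $f$. Apply Lemma~\ref{lem:step} until $D\le1$. This takes $O(1)$ steps, and $f$ is then a function of $\Ot(s)$ members of $\mathcal P_{d-1}(\F^n)$ and of the final expansion. That expansion has depth zero and digit sum one. Each of its $O(1)$ digit types contributes a Frobenius power of a linear form. Since $d\ge2$, the theorem follows.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:top}}

For $0\le i\le j$, let $T_i$ be the $(D-i(p-1))$-th derivative of $\Tr(p^iP)$. By Lemma~\ref{lem:terms}(b), this is a multilinear form over $\F_p$, where we identify $p^{-1}\Z/\Z$ with $\F_p$. By the Cauchy--Schwarz inequality, $\bias(T_0)\ge q^{-2^Ds}$.

The difference operator $\partial_h$ satisfies $(1+\partial_h)^p=1$. Expanding this identity gives, as in~\cite{TZ12},
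\[
T_{i+1}(h,h_2,\ldots)=-T_i(\underbrace{h,\ldots,h}_{p},h_2,\ldots).
\]
Suppose that $\bias(T_i)\ge q^{-O(s)}$. By Theorem~\ref{thm:CY} over $\F_p$, $T_i$ is a sum of $O(ms)$ products. Since $w\ge2$, the last slot of $T_{i+1}$ is not $h$. In each product take the factor that avoids the last slot. These factors are $O(ms)$ homogeneous polynomials of degree at most $d$ in the other arguments of $T_{i+1}$. On their common zeros, $T_{i+1}$ vanishes identically in its last slot. By Warning's theorem, $\bias(T_{i+1})\ge q^{-O(s)}$. By induction, $\bias(T_j)\ge q^{-O(s)}$.

Only the leading terms contribute to $T_j$. For $\ba\in(\Z/m)^w$, let $T_\ba$ be the restriction of $\pol(\sum_\tau\widetilde u_\tau)$ in which slot $l$ uses the group of variables $a_l$. Shifting $\ba$ replaces $T_\ba$ by a Galois conjugate, so
\[
T_j(h_1,\ldots,h_w)=\sum_{\ba:\ a_1=0}\Tr_{\F/\F_p}T_\ba\big(h_1^{p^{a_1}},\ldots,h_w^{p^{a_w}}\big).
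\]
Only $O(1)$ of the summands are nonzero.

Let $c$ generate $\F$ over $\F_p$. For $l\ge2$ and $b\in\Z/m$, consider the operation
\[
T\mapsto T(h_1,\ldots,ch_l,\ldots,h_w)-T(c^{p^b}h_1,h_2,\ldots,h_w).
\]
It at most doubles the analytic rank over $\F_p$. It multiplies $T_\ba$ by $c^{p^{a_l}}-c^{p^b}$, which is zero exactly when $a_l=b$. So $O(1)$ such operations isolate a nonzero multiple of any one summand. Hence every $T_\ba$ has analytic rank $O(s)$ over $\F$. Since $\pol\widetilde u_\tau$ is a sum of $O(1)$ forms $T_\ba$, Theorem~\ref{thm:CY} completes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:step}}

We first write $P$ as an expansion with a smaller leading pair, plus a structured function $\Gamma$. Then we restore the bias.

\paragraph{Digit sum one.}
Suppose that $w=1$, so that $j\ge1$. Each digit type contributes a summand $\varphi^a(\Lambda)$ to $U$, where $\Lambda=\sum_ic_i[x_i]$ and $p^{j+a}\le d$. The function $p^{-j-1}\varphi^a(\Lambda^{p^j})$ depends only on the linear form $\Lambda\bmod p$. Expand it by the multinomial theorem. The pure powers give $p^{-j-1}\varphi^{j+a}(\Lambda)$, up to terms of smaller depth and no greater cost.

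Consider any other exponent $\beta$, with $|\beta|=p^j$. Its multinomial coefficient has $p$-adic valuation $\kappa\ge1$, where $1+\kappa(p-1)$ is the total of the base $p$ digits of the $\beta_i$. If $\kappa>j$ the term vanishes. Otherwise $p^{j-\kappa}$ divides every $\beta_i$, and we get a term of depth $j-\kappa$, additive degree at most $D$ and cost at most $p^{j+a}$. So subtracting these $O(1)$ functions, whose sum we call $\Gamma$, lowers the leading pair.

\paragraph{Digit sum at least two.}
We treat each Frobenius orbit of digit types in $U$ separately. Let $\tau$ be a type of least degree in the orbit, and let $U'$ be the part of $U$ in the orbit. Choose $\xi\in\cO$ whose conjugates under the stabilizer of $\tau$ sum to $1$. Then $\Tr U'=\Tr(\xi\widetilde U_\tau)$.

If $p^j\deg\tau<d$, we replace $U'$ by $\xi\widetilde U_\tau$. This does not change the bias. Each part of $U'$ is a Frobenius conjugate of a polynomial of type $\tau$, so by Lemma~\ref{lem:terms}(a) the change in $P$ is a function of $O(1)$ members of $\mathcal P_{d-1}(\F^n)$.

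If $p^j\deg\tau=d$, then every type in $U'$ has the same degree as $\tau$. If a shift by $k$ preserves this degree, then $dp^k\equiv d\pmod{q-1}$, so all $d$-th powers are fixed by $\varphi^k$. The hypothesis on $\F$ forces $k\equiv0\pmod m$. Thus $\xi=1$ and $U'=\widetilde U_\tau$ already.

In both cases, Lemma~\ref{lem:top} and Theorem~\ref{thm:sym} give
\begin{equation}\label{eq:dec}
\xi\widetilde u_\tau=\sum_{i=1}^{\Ot(s)}g_ih_i+\gamma_p(u'),
\end{equation}
using only the groups of variables that occur in $\tau$. Take the part of digit type $\tau$. At the price of a constant factor in the number of products, we may assume that each $g_i$ and $h_i$ has a single digit type, that these two types add up to $\tau$, and that $u'$ has type $\tau/p$. If $u'\ne0$, then $w\ge2p$.

Let $G_i$, $H_i$ and $Z$ be the lifts of $g_i$, $h_i$ and $u'$ with Teichm\"uller coefficients. The polynomial $(Z^p-\varphi Z)/p$ has coefficients in $\cO$. By \eqref{eq:gamma} and $(p-1)!\equiv-1\pmod p$, its part of digit sum $w$ reduces to $-\gamma_p(u')$. Hence
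\[
\xi\widetilde U_\tau=\sum_iG_iH_i-\frac{Z^p-\varphi Z}{p}+Z',
\]
where $\deg Z'\le\deg\tau$, and each monomial of $Z'$ has digit sum less than $w$ or a coefficient divisible by $p$. It follows that
\[
\frac{\varphi^j(\xi\widetilde U_\tau)}{p^{j+1}}=\varphi^j\Big(\frac{\sum_iG_iH_i}{p^{j+1}}-\frac{Z^p}{p^{j+2}}\Big)+\frac{\varphi^{j+1}Z}{p^{j+2}}+\frac{\varphi^jZ'}{p^{j+1}} .
\]
The last two summands consist of terms of cost at most $p^j\deg\tau$ and additive degree less than $D$. For the middle one this holds because $w>p$ implies
\[
w/p+(j+1)(p-1)<w+j(p-1).
\]
The first summand depends only on $G_i$, $H_i$ and $Z$ modulo $p^{j+1}$. Let $\Gamma$ be its sum over all the orbits.

\paragraph{Restoring the bias.}
In both cases we now have an expansion $P_1$, with a smaller leading pair, such that $P_1+\Gamma$ has bias at least $q^{-s}$. The function $\Gamma$ depends only on $c=\Ot(s)$ polynomials $Y_l$ modulo $p^{j'+1}$. Here $j'=0$ in the first case and $j'=j$ in the second. The terms of $p^{-j'-1}\varphi^{j'}(Y_l)$ have cost less than $d$ and additive degree less than $D$.

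Expand $e(\Tr\Gamma)$ in the characters of $(\cO/p^{j'+1})^c$. Every coefficient has absolute value at most $1$. So for some $c_l\in\cO$ the expansion
\[
P'=P_1+p^{-j'-1}\varphi^{j'}\Big(\sum_lc_lY_l\Big)
\]
has bias at least $q^{-s-(j'+1)c}$. Its leading pair is smaller than $(D,j)$. By Lemma~\ref{lem:terms}(a), $P-P'$ is a function of $\Ot(s)$ members of $\mathcal P_{d-1}(\F^n)$. \qed

\subsection{Some more consequences}\label{sec:cons}

We use the following standard fact. If a function $\Psi$ of modulus one depends only on $g_1,\ldots,g_c:\F^n\to\F$, then $|\E_x\Psi(x)\chi(-g(x))|\ge q^{-c}$ for some linear combination $g$ of the $g_i$. To see this, expand one factor of $\E|\Psi|^2=1$ in the characters of $\F^c$.

For example, suppose that $f=\sum_{i\le s}x_{i,1}\cdots x_{i,d}$ has rank $c$. Then $f-g$ has bias at least $q^{-c}$ for some $g$ of degree less than $d$, so $\AR(\pol f)\le2^dc$. Since $\pol f$ is a direct sum of $s$ nonzero forms, $c=\Omega(s)$.

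\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Let the subfield be $\F'=\F_{p^k}$. Then $d=t(q-1)/(p^k-1)$ for an integer $t$. Put
\[
f_0=\sum_{i=1}^M(x_{i,1}\cdots x_{i,t})^{(q-1)/(p^k-1)} .
\]
This polynomial takes values in $\F'$. Choose $\xi_0\neq0$ with $\Tr_{\F/\F'}\xi_0=0$. Then $f=\xi_0f_0$ has bias $1$.

Let $c=\rank_d(f)$, and choose $\xi_1$ with $\Tr_{\F/\F'}\xi_1=1$. The polynomial $\xi_1f_0$ also has rank $c$. So $P=(\xi_1f_0-g)/p$ has bias at least $q^{-c}$ for some $g$ of degree less than $d$, which we may take without constant term.

All monomials of $f_0$ have the same digit type $\tau$, with digit sum $w=tm/k\ge2$. The stabilizer of $\tau$ is the Galois group of $\F/\F'$, and every shift of $\tau$ has degree at least $d$. While the leading pair exceeds $(w,0)$, the leading terms have cost less than $d$. So we can apply Lemma~\ref{lem:step}, and it adds only terms of cost less than $d$.

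After $O(1)$ steps the leading pair is $(w,0)$ and the bias is at least $q^{-\Ot(c)}$. The only leading terms with type in the orbit of $\tau$ are those of $\xi_1f_0$. Hence $\widetilde u_\tau$ is $f_0$, written in the variables $x_{i,a}$. By Lemma~\ref{lem:top}, its polarization has partition rank $\Ot(c)$. This polarization is a direct sum of $M$ nonzero forms, so $M\le\Ot(c)$. Thus $c\to\infty$ as $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gowers}]
Let $u$ be the degree $d$ part of the reduced polynomial $f$. Then $\bias(\pol u)=\|\chi(f)\|_{U^d}^{2^d}$, so $\PR(\pol u)=O(s)$ by Theorem~\ref{thm:CY}. Run the argument from \eqref{eq:dec} with $j=0$. It gives $f/p=P_1+\Gamma$ up to a constant, where $P_1$ is an expansion of additive degree less than $d$, and $\Gamma$ is a function of $\Ot(s)$ members of $\mathcal P_{d-1}(\F_p^n)$. Apply the fact above to $\Psi=e(\Gamma)$, and take $P=P_1+g/p$. By Lemma~\ref{lem:terms}(b), $P$ is a non-classical polynomial of degree less than $d$.
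\end{proof}

\end{document}
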